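# Union and Separation for Unambiguous Automata Need $2^{n^{\Omega(1)}}$ States

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present two lower bounds on the cost of removing ambiguity from finite automata. First, the union of two unambiguous automata with $n$ states can require an unambiguous automaton with $2^{n^{\Omega(1)}}$ states. The same gap separates ambiguity $k+1$ from ambiguity $k$, for every $k$. Second, a language can require an unambiguous automaton with $2^{n^{\Omega(1)}}$ states although both the language and its complement have nondeterministic automata with $n$ states. Both results hold over a binary alphabet. The previous bounds, due to Göös, Kiefer, and Yuan, are quasi-polynomial, which is the limit of two-party communication arguments. To pass this limit, we abstract whole sets of runs to selections of predicates, prune and compose the selections, and construct a concrete word only at the end.

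## 1 Introduction

A nondeterministic finite automaton (NFA) is *$k$-ambiguous* if no word has more than $k$ accepting runs. For $k=1$, it is *unambiguous* (a UFA). Unambiguous automata can be exponentially smaller than deterministic ones, and yet their equivalence is decidable in polynomial time. Turning an arbitrary NFA into a UFA costs exponentially many states [14, 15]. There are two basic situations, however, in which one may hope for a much cheaper construction.

The first is *union*. Two UFAs placed side by side form an automaton with at most two runs per word, so there is only one run to get rid of. The second is *separation*. Colcombet [5] conjectured that the languages of two disjoint NFAs can be separated by a UFA of polynomial size. In particular, a language would have a small UFA whenever it and its complement have small NFAs.

Göös, Kiefer, and Yuan [8] ruled out polynomial constructions. They proved a lower bound of $n^{\tilde\Omega(\log n)}$ for union and of $n^{\Omega(\log n)}$ for separation. The known upper bounds are exponential, and they left it open whether the lower bounds can be raised or the upper bounds lowered. Their method cuts the input in two and bounds the communication across the cut. In both situations, every cut has a deterministic protocol with $O(\log^2 n)$ bits [1, 24]. No argument about a single cut can therefore exclude a quasi-polynomial construction.

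Our contribution is to show that both problems need $2^{n^{\Omega(1)}}$ states.

The approach resembles the realizability logic of Meyer, Tepe, and Wolff [16]. They analyze a whole set of candidate programs at once, and abstract it to a *selection*: a finite set of predicates, each of which some candidate can realize. Selections compose, and dropping a predicate is always sound. A concrete program is extracted after the analysis has succeeded. We treat the accepted words of an automaton as the candidates. The object we synthesize is a word on which a small automaton has too many runs or gives the wrong answer.

Our words are sequences of bit vectors, called columns. A *pattern* prescribes one bit in each column, and a predicate is a set of patterns. An automaton realizes a predicate if every pattern in it is matched by an accepted word.

For an example, take two columns of two bits each, so that there are 16 patterns. Let the automaton guess a value and check that both columns start with it. Each guess realizes the 9 patterns that do not contradict it. The selection of both predicates covers 14 patterns. Dropping one predicate shortens the description and loses coverage.

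Our technical result is that, for long columns, pruning loses little. An automaton with $2^b$ states can be under-approximated by a description of $b^{O(1)}$ bits. There are few such descriptions, so a single list of $b^{O(1)}$ random patterns is representative for all of them. The patterns in the list are pairwise contradictory, which makes guessing one of them unambiguous. Yet planting one of them in a random word preserves almost all of the expected number of runs. With $k+1$ independent tracks, each planted pattern then contributes a run of its own.

Separation needs a further step, because the complement must become easy for NFAs and remain hard for UFAs. We add segments that eliminate almost all patterns, but hide which ones. An NFA can exploit them by guessing where to test each pattern. A rank argument shows that a small automaton of low ambiguity has to get by without them.

The paper makes the following contributions.

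- A compositional under-approximation of automata by small selections (Section 3).
- A list of patterns that can be planted against all small automata at once (Section 4).
- The lower bound for union, and with it a gap of $2^{n^{\Omega(1)}}$ between any two consecutive constant degrees of ambiguity (Section 5).
- The lower bound for separation, which holds even against ambiguity $n^{\Omega(1)}$ (Section 6).

Our witnesses are obtained by the probabilistic method, and the constants in the exponents are small. We do not determine the optimal exponents.

## 2 Preliminaries

We fix the automaton model, the parameters, and the two inequalities that we use without proof.

### 2.1 Automata

NFAs may have several initial states and have no $\varepsilon$-transitions. We write $L(A)$ for the language of $A$ and $h_A(x)$ for the number of accepting runs on $x$. For a subset $\Omega$ of a finite universe, $\Pr[\Omega]$ is its density. Expectations are uniform unless stated otherwise, and $\log$ is to base 2. For functions on separate arguments, $(f\otimes f')(x,x')=f(x)f'(x')$.

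### 2.2 Parameters

Throughout, $b$ is a sufficiently large power of two, and

$$r=b^3,\qquad q=br=b^4,\qquad \ell=r^2=b^6,\qquad T=b^{94},\qquad w=\lceil 6q\ln T\rceil .$$

A *column* is an element of $\Gamma=\{-1,1\}^q$, written as $q$ bits. A *literal* is an element $(a,\sigma)$ of $\Lambda=[q]\times\{-1,1\}$. A column satisfies it if its $a$-th entry is $\sigma$. A *pattern* of length $t$ is an element $p\in\Lambda^t$. A word $x\in\Gamma^t$ *matches* $p$, written $x\models p$, if $x_j$ satisfies $p_j$ for all $j$.

Two patterns *conflict* at a position if their literals there are $(a,\sigma)$ and $(a,-\sigma)$. No word matches two conflicting patterns.

### 2.3 Inequalities

*Hoeffding's inequality* [9]. The average of $M$ independent random variables with values in $[0,C]$ differs from its expectation by more than $\eta$ with probability at most $2\exp(-2M\eta^2/C^2)$.

*Bonami's inequality* [3]. Let $h:\{-1,1\}^N\to\mathbb R$ have the multilinear expansion $h(x)=\sum_S\hat h(S)\prod_{i\in S}x_i$. For $0\le\delta\le1$,

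$$\sum_S\delta^{|S|}\hat h(S)^2\le\big(\mathbb E|h|^{1+\delta}\big)^{2/(1+\delta)}.$$

## 3 Selections for Automata

We abstract sets of words by the patterns they can match, and show that the abstraction can be kept small. Omitted proofs are in Appendix A.

### 3.1 Sketches

A *sketch* of length $t$ is a layered automaton over $\Gamma$. It has state sets $Q_0,\dots,Q_t$, transition relations $\delta_j\subseteq Q_{j-1}\times\Gamma\times Q_j$, initial states in $Q_0$, and final states in $Q_t$. It is *small* if $|Q_j|\le2^b$ for all $j$.

If $r$ divides $t$, we cut the positions into $r$ *blocks* of equal length. A *piece* is the sketch for one block, with one initial and one final state chosen. A small sketch has at most $r4^b$ pieces.

The *skeleton* of an accepting run is the sequence $z$ of its $r+1$ states at the block boundaries. It determines pieces $A_{z,1},\dots,A_{z,r}$. With $z$ ranging over all skeletons,

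$$L(A)=\bigcup_z L(A_{z,1})\times\dots\times L(A_{z,r}),\qquad h_A=\sum_z h_{A_{z,1}}\otimes\dots\otimes h_{A_{z,r}}.\tag{1}$$

### 3.2 Realizability

A *predicate* is a set of patterns, and a *selection* is a finite set of predicates. The *shadow* of $\Omega\subseteq\Gamma^t$ is the predicate

$$\mathit{sh}(\Omega)=\{p\in\Lambda^t\mid\exists x\in\Omega.\ x\models p\}.$$

A sketch $A$ *realizes* a predicate if the predicate is contained in $\mathit{sh}(L(A))$. Shadows commute with products and unions, so realizable predicates compose along (1). A *box* is a predicate of the form $P_1\times\dots\times P_t$ with $P_j\subseteq\Lambda$. The words that follow one fixed sequence of states form a product set, and so their shadow is a box.

To count runs, we need a weighted version. The *profile* of $h:\Gamma^t\to\mathbb R_{\ge0}$ is

$$h^\sharp(p)=\mathbb E[\,h(x)\mid x\models p\,].$$

Taking profiles is linear and commutes with $\otimes$. A random match of a random pattern is a uniform word, so $\mathbb E h^\sharp=\mathbb E h$. The shadow of $\Omega$ is the support of $1_\Omega^\sharp$.

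Profiles are nearly constant, even for sets of density $2^{-O(b)}$. The bound does not depend on the length $t$.

**Lemma 1 (Concentration).** *Let $K\ge1$ and $0\le h\le K\cdot\mathbb Eh$. Then $\mathbb E[(h^\sharp)^2]\le K^{2/q}(\mathbb Eh)^2$.*

### 3.3 Pruning

A piece of length $r$ realizes a selection with one box for each of its exponentially many state sequences. We prune this selection to polynomially many boxes before we compose the blocks. The outcome lies in a family that does not depend on the sketch.

**Lemma 2 (Pruning).** *There is a family $\mathcal C$ of subsets of $\Lambda^\ell$, each of density at least $2^{-16}$, with $\log|\mathcal C|\le b^{17}$ and the following property. Every small sketch that accepts at least half of $\Gamma^\ell$ realizes a member of $\mathcal C$.*

If the ambiguity is bounded, pruning also preserves almost all of the expected number of runs.

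**Lemma 3 (Weighted Pruning).** *There is a family $\mathcal F$ of functions $\Lambda^\ell\to[0,b^6]$ with $\log|\mathcal F|\le b^{73}$ and the following property. For every small $b$-ambiguous sketch $A$ of length $\ell$ with $\mu=\mathbb Eh_A\ge2^{-b}$, some $F\in\mathcal F$ satisfies $\mu F\le h_A^\sharp$ pointwise and $\mathbb EF\ge1-1/b$.*

### 3.4 Discussion

*On the intermediate level.* A typical transition excludes up to an $O(1/r)$ fraction of the literals. Over $r^2$ columns, the box of a single run may thus become exponentially sparse. By Lemma 1, a typical piece also excludes only an $O(1/r)$ fraction of the patterns, although it spans $r$ columns. Composing $r$ pieces leaves a constant density. This is the gain from keeping alternatives in a selection.

*On under-approximation.* The inequality $\mu F\le h_A^\sharp$ holds at every pattern. It therefore holds on a short list of patterns, even if the sketch was designed with that list in mind.

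## 4 Planting Patterns

We now choose the patterns for both applications. To *plant* from a set $\mathcal P$ of patterns means to draw $p\in\mathcal P$ uniformly and then a uniform word that matches $p$.

**Theorem 4 (Planting).** *There are patterns $p_0,\dots,p_{T-1}\in\Lambda^\ell$, divided into groups $\mathcal P_1,\dots,\mathcal P_q$ of equal size, with the following properties.*

- **(CONFLICT)** *Any two patterns with different indices conflict in every interval of $w$ positions.*
- **(HIT)** *Every small sketch that accepts at least half of $\Gamma^\ell$ accepts a word that matches one of the patterns.*
- **(COUNT)** *For every small $b$-ambiguous sketch $A$ of length $\ell$ and every $a\in[q]$, a word $x$ planted from $\mathcal P_a$ satisfies*
$$\mathbb E_{x\text{ planted}}\,h_A(x)\ \ge\ (1-2/b)\,\mathbb Eh_A-2^{-b}.$$

*Proof.* Draw the patterns independently and uniformly. Two of them conflict at a given position with probability $1/(2q)$. They have no conflict in a given interval with probability at most $e^{-w/2q}\le T^{-3}$. Hence (CONFLICT) fails with probability at most $\ell/T$.

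Call the members of $\mathcal F$ and the indicators of the members of $\mathcal C$ *tests*. There are at most $2^{b^{73}+1}$ tests, and each group has $b^{90}$ patterns. By Hoeffding's inequality, the average of a test over a group differs from its expectation by more than $1/b$ with probability at most $2\exp(-2b^{76})$. So there is an outcome with (CONFLICT) in which no test deviates by more than $1/b$ on any group.

As $2^{-16}>1/b$, every member of $\mathcal C$ then contains one of the patterns, and Lemma 2 yields (HIT). Property (COUNT) is trivial if $\mu=\mathbb Eh_A<2^{-b}$. Otherwise, take $F$ from Lemma 3. The planted expectation is the average of $h_A^\sharp$ over $\mathcal P_a$. It is at least $\mu$ times the average of $F$, and that average is at least $1-2/b$. ∎

We fix these patterns for the rest of the paper. At most a $T2^{-\ell}$ fraction of $\Gamma^\ell$ matches any of them.

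## 5 Application: Union

We show that a small automaton for the union of $k+1$ unambiguous automata may be unable to save even one run.

**Theorem 5 (Union).** *There is a constant $c>0$ such that the following holds for all sufficiently large $n$ and all $1\le k\le n^c$. There are $k+1$ UFAs over $\{0,1\}$, with at most $n$ states in total, such that every $k$-ambiguous NFA for the union of their languages has at least $2^{n^c}$ states.*

The case $k=1$ is the union problem of [8]. For general $k$, the given automata together form a $(k+1)$-ambiguous NFA with at most $n$ states.

### 5.1 The Languages

Let $1\le k\le\sqrt b/3$. A word consists of a header and a body. The *header* encodes sets $H=(H_0,\dots,H_k)$, $H_i\subseteq[q]$, in $(k+1)q$ bits. The *body* consists of $\ell$ tuples of $k+1$ columns. The $i$-th columns of the tuples form the *track* $x^i\in\Gamma^\ell$. For $0\le i\le k$, let

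$$L_i=\{(H,x^0,\dots,x^k)\mid\exists a\in H_i.\ \exists p\in\mathcal P_a.\ x^i\models p\}.$$

For a fixed pattern, the condition prescribes $\ell+1$ bits, and an automaton consisting of one path checks it. By (CONFLICT), the disjoint union of these $T$ paths is a UFA for $L_i$. The $k+1$ UFAs have $b^{O(1)}$ states in total, with an absolute exponent.

The header will allow us to tell the runs for different tracks apart.

### 5.2 The Lower Bound

*Proof of Theorem 5.* Suppose $N$ is a $k$-ambiguous NFA for $L_0\cup\dots\cup L_k$ with at most $2^b$ states. We treat the header and each tuple of columns as single letters. This does not increase the ambiguity.

*Fixing the header.* For a state $u$, let $\mathcal H_u$ be the set of headers that lead from an initial state to $u$. We say that $u$ *pins* $(i,a)$ if $a\in H_i$ for all $H\in\mathcal H_u$. If $\Pr[\mathcal H_u]\ge2^{-b-1}$, then $u$ pins at most $b+1$ pairs. The remaining sets $\mathcal H_u$ cover at most half of the headers. By Hoeffding's inequality, only an $o(1)$ fraction of the headers has some $|H_i|<q/4$. We can therefore fix a header $H$ such that all $|H_i|\ge q/4$ and every state reached by $H$ pins at most $b+1$ pairs.

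For $a=(a_0,\dots,a_k)\in H_0\times\dots\times H_k$, let $U_i(a)$ consist of the states reached by $H$ that pin $(i,a_i)$ and pin no $(j,a_j)$ with $j\ne i$. Let $h_{i,a}(x^0,\dots,x^k)$ count the paths on the body from $U_i(a)$ to a final state. The sets $U_0(a),\dots,U_k(a)$ are disjoint, and each such path extends to an accepting run. Hence, on every body,

$$h_{0,a}+\dots+h_{k,a}\le k.\tag{2}$$

*Planting one track.* Fix $i$. Draw $a$ uniformly, plant $x^i$ from $\mathcal P_{a_i}$, and draw the other tracks uniformly and independently. The word is in $L_i$. Let $u$ be the state after the header in its first accepting run, in some fixed order on runs.

Except with probability $kT2^{-\ell}$, no other track matches a pattern. In this case $u$ pins $(i,a_i)$. Otherwise, we could exchange the header for some $H'\in\mathcal H_u$ with $a_i\notin H'_i$. The new word would be accepted. But it belongs to no $L_j$, because $x^i$ matches only the planted pattern.

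The state $u$ is independent of $(a_j)_{j\ne i}$. It thus pins some $(j,a_j)$ with $j\neq i$ with probability at most $4(b+1)/q$. Altogether, $u\in U_i(a)$ with probability at least $1-1/b$. The expectation of $h_{i,a}$ in this experiment is therefore at least $1-1/b$.

*Planting all tracks.* One at a time, replace each uniform track $x^j$ by a track planted from $\mathcal P_{a_j}$. Once $a$ and the other tracks are fixed, $h_{i,a}$ is the run count of a small $k$-ambiguous sketch that reads $x^j$. So (COUNT) applies to each replacement. After $k$ replacements, the expectation of $h_{i,a}$ is at least

$$(1-2/b)^k(1-1/b)-k2^{-b}\ \ge\ 1-\frac{2(k+1)}b .$$

The final experiment, with all tracks planted, is the same for every $i$. Summing over $i$, the left side of (2) has expectation at least $k+1-2(k+1)^2/b$. This exceeds $k$, since $2(k+1)^2\le8k^2<b$. We have a contradiction, so $N$ has more than $2^b$ states.

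Given $n$, take the largest power of two $b$ for which our polynomial bound on the UFAs is at most $n$. Then $b=n^{\Omega(1)}$, and the theorem follows. ∎

## 6 Application: Separation

We show that small nondeterministic automata for a language and its complement do not yield a small automaton of low ambiguity.

**Theorem 6 (Separation).** *There is a constant $c>0$ such that, for all sufficiently large $n$, some language $L\subseteq\{0,1\}^*$ has the following properties.*

1. *$L$ has a UFA with at most $n$ states.*
2. *The complement $\overline L$ has an NFA with at most $n$ states.*
3. *Every NFA for $\overline L$ of ambiguity at most $n^c$ has at least $2^{n^c}$ states.*

The only language that contains $\overline L$ and avoids $L$ is $\overline L$ itself. Colcombet's conjecture thus fails by a margin of $2^{n^c}$, even if the automaton for the language to be avoided is unambiguous.

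### 6.1 Gadgets

We need a search problem that always has a solution, where solutions are easy to check and hard to single out. We use Tseitin's parity constraints [22], with every variable hidden behind a pointer.

Let $\beta=\lfloor b^{1/3}\rfloor$, and let $(V,E)$ be the square grid graph with $(2\beta+1)^2$ vertices. Put $m=|E|$, and let $g$ be the least power of two with $g\ge2m$. A *gadget input* is a pair

$$y=(\alpha,\tau)\in Y=[g]^E\times\{-1,1\}^{E\times[g]} .$$

It is written in binary, with $\alpha$ before $\tau$, so that every bit string of the right length is a gadget input. It gives each edge the value $\xi_e=\tau(e,\alpha_e)$.

A vertex is *violated* if the values of its incident edges multiply to $+1$. The product of these products over all vertices is $+1$, and $|V|$ is odd. Hence every gadget input violates some vertex.

A function $h:Y\to\mathbb R$ is *informative* if there is a vertex that is violated by every $y$ with $h(y)\ne0$. The rank of $h$ is that of the matrix with rows $\alpha$ and columns $\tau$. The next lemma is an instance of the rank method for monotone span programs [17, 19, 20]. We give a direct proof in the appendix.

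**Lemma 7 (Gadget).** *If the constant function $1$ is a linear combination of informative functions, then their ranks sum to at least $2^{\beta-1}$.*

### 6.2 The Language

A *sieve* is a sequence of $\kappa=\lceil2|V|\ln T\rceil$ gadget inputs. We assign vertices $v_{\pi,1},\dots,v_{\pi,\kappa}$ to each index $\pi\in\{0,\dots,T-1\}$. The index *passes* a sieve if, for all $j$, the $j$-th gadget input does not violate $v_{\pi,j}$.

**Lemma 8 (Sieve).** *The vertices can be assigned so that every sieve is passed by fewer than $\kappa$ indices.*

We fix such an assignment. Our words consist of $T$ sieves, numbered from $0$, and $\ell$ columns. Column $x_{j+1}$ stands directly before sieve $jT/\ell$. Columns and sieves are called *segments*. An index $\pi$ passes column $x_j$ if the column satisfies the $j$-th literal of $p_\pi$.

The language $L$ consists of the words of this length in which some index passes all segments.

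**Lemma 9 (Small Automata).** *$L$ has a UFA and $\overline L$ has an NFA, each with $b^{O(1)}$ states.*

The UFA guesses the index. The NFA guesses a schedule that assigns a sieve to every index. It watches an index from that sieve until the index fails a segment. For a suitable schedule, it never watches more than three indices at a time.

### 6.3 The Lower Bound

*Proof of Theorem 6.* Let $N$ be a $k$-ambiguous NFA for $\overline L$ with $s$ states. We show

$$(2s)^{3k}\ge2^{\beta-1}.\tag{3}$$

This suffices. Choosing $b=n^{\Omega(1)}$ according to Lemma 9 gives the first two properties and $\beta=n^{\Omega(1)}$. Then (3) gives the third property for a small enough $c$. Assume from now on that (3) fails.

*An exact identity.* For $1\le i\le k$, let $N_i$ simulate $i$ runs of $N$ in parallel. With $i-1$ flags, it checks that the runs are strictly increasing in lexicographic order. It has exactly $\binom{h}{i}$ accepting runs on a word on which $N$ has $h$.

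Let $N'$ be the disjoint union of the $N_i$, and give the runs of $N_i$ the sign $(-1)^{i+1}$. Then $N'$ accepts $\overline L$ and has $s'\le(2s)^k$ states. By inclusion–exclusion, the signs of its accepting runs sum to $1$ on every word of $\overline L$. Our assumption gives $s'^3<2^{\beta-1}$, and in particular $s'\le2^b$.

*Removing the gadgets.* For states $u,u'$ of $N'$, let $h_{u,u'}(y)$ count the paths from $u$ to $u'$ on the gadget input $y$. Summing over the state between $\alpha$ and $\tau$ shows that $h_{u,u'}$ has rank at most $s'$. There are $s'^2$ such functions. By Lemma 7, the informative ones do not span the constant $1$. So there is a linear functional $\varphi:\mathbb R^Y\to\mathbb R$ with $\varphi(1)=1$ that vanishes on all informative $h_{u,u'}$.

We define a sketch $B$ of length $\ell$. Its layers are copies of the state set of $N'$, with the same initial and final states. A transition reads a column as $N'$ does, and then makes one jump for each of the $\kappa T/\ell$ gadget inputs that follow. A jump from $u$ to $u'$ is allowed if $h_{u,u'}$ is not informative. The sketch $B$ is small.

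*$B$ accepts most words.* Let $x\in\Gamma^\ell$ match none of the patterns. Every choice of gadget inputs $y_1,\dots,y_{\kappa T}$ completes $x$ to a word of $\overline L$. We group the accepting runs of $N'$ by their sequence $z$ of states at the boundaries of columns and gadget inputs. This gives

$$\sum_z C_z(x)\prod_{j=1}^{\kappa T}h_{u_j(z),u'_j(z)}(y_j)=1\qquad\text{for all }y_1,\dots,y_{\kappa T}.$$

Here $z$ leads from an initial to a final state, and $u_j(z),u'_j(z)$ are its states around the $j$-th gadget input. The coefficient $C_z(x)$ is the sign of $z$ times the product of its path counts on the columns.

Apply $\varphi$ in each of the arguments $y_j$. The right side remains $1$, so some summand is nonzero. For its sequence $z$, all columns can be read and no $h_{u_j(z),u'_j(z)}$ is informative. Hence $B$ accepts $x$. It follows that $B$ accepts at least half of $\Gamma^\ell$.

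*Realizing a wrong word.* By (HIT), $B$ accepts some $x$ that matches a pattern $p_\pi$. Fix an accepting run together with its jumps. Each jump, say from $u$ to $u'$, stands for a gadget input in which $\pi$ has an assigned vertex. As $h_{u,u'}$ is not informative, some gadget input leads $N'$ from $u$ to $u'$ and does not violate that vertex. Insert these inputs into $x$.

The resulting word is accepted by $N'$, and $\pi$ passes all of its segments. It thus belongs to both $\overline L$ and $L$, a contradiction. ∎

## 7 Related Work

The closest work is that of Göös, Kiefer, and Yuan [8], whose bounds for union and separation we improve. Their witness for union is also a disjunction of independent copies. They lift a lower bound for conical juntas to nonnegative rank, and they derive the separation bound from sparse set disjointness [19]. They suggest multi-party communication as a way forward. Our argument uses many cuts at two scales. On the positive side, union is possible with $\mathrm{poly}(n)\cdot2^{n/2}$ states [8, 12]. Vinall-Smeeth [23] transfers quasi-polynomial bounds from [8] to structured circuits. Van Bremen and Pote [4] give a recent superpolynomial separation for unstructured circuits.

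Leung separates exponential from polynomial ambiguity [14], and finite ambiguity from unambiguity [15]. In the latter result, the ambiguity grows with the automaton. Hromkovič and Schnitger [10] separate the degrees of polynomial ambiguity. For constant ambiguity, the standard tool is the rank bound obtained by inclusion–exclusion [11, 13], and the automaton $N'$ in Section 6.3 is that construction. Rank alone cannot prove Theorem 5, because a $(k+1)$-ambiguous NFA with $n$ states has rank $n^{O(k)}$ at every cut. We are not aware of an earlier bound beyond quasi-polynomial between two constant degrees of ambiguity.

With Meyer, Tepe, and Wolff [16], whose terminology we adopt, we share the abstraction of a set of candidates by an under-approximating selection, its bottom-up composition, and the late extraction of a witness. They do not consider state complexity, and we use none of their theorems. Replacing intermediate results by members of a fixed small class is also the principle of Razborov's approximation method [18]. Applying Bonami's inequality to the dense sets induced by short messages is a standard technique, see [7]. The sampling step in Lemma 3 is Althöfer's sparsification [2].

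Lemma 7 combines Razborov's rank measure [19], Sherstov's pattern matrices [21], and the degree gaps of Robere, Pitassi, Rossman, and Cook [20], developed further in [17]. Gál [6] relates such linear combinations to span programs. We claim no novelty for this type of bound. What is new is its use, together with sieves and schedules, to supply information that an NFA can exploit and a UFA cannot.

## A Proofs

### A.1 Proofs for Section 3

**Proof of Lemma 1.** Expand $h$ in the variables indexed by $[t]\times[q]$. Conditioning on $x\models p$ fixes one variable per column and leaves the others uniform. For $p=((a_j,\sigma_j))_{j\in[t]}$, this gives

$$h^\sharp(p)=\sum_{J\subseteq[t]}\hat h(\{(j,a_j)\mid j\in J\})\prod_{j\in J}\sigma_j .$$

Square this and average over the signs, which removes the mixed terms. Then average over the $a_j$. A set $S$ occurs with probability $q^{-|S|}$ if it has at most one variable per column, and never otherwise. With $\delta=1/q$ and $\mu=\mathbb Eh$, Bonami's inequality yields

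$$\mathbb E[(h^\sharp)^2]\le\sum_S\delta^{|S|}\hat h(S)^2\le\big((K\mu)^\delta\mu\big)^{2/(1+\delta)}\le K^{2\delta}\mu^2 .\qquad∎$$

**Proof of Lemma 2.** For a nonempty set $\Omega$ of words, put $\psi_\Omega=1_\Omega^\sharp/\Pr[\Omega]$. This function has mean $1$ and support $\mathit{sh}(\Omega)$. By Cauchy–Schwarz and Lemma 1, every predicate $P$ satisfies

$$\big(\mathbb E[\psi_\Omega1_P]\big)^2\le\Pr[\Omega]^{-2/q}\cdot\Pr[P\cap\mathit{sh}(\Omega)].\tag{4}$$

*One block.* Let $\Omega\subseteq\Gamma^r$ be the language of a piece of a small sketch, with $\Pr[\Omega]\ge2^{-3b}$. We claim that $\mathit{sh}(\Omega)$ contains a union $P$ of at most $64r^2$ boxes with $\Pr[P]\ge1-10/r$.

The piece has at most $2^{br}=2^q$ state sequences $\rho$ from its initial to its final state. Let $W_\rho\subseteq\Omega$ be the set of words that follow $\rho$. Its shadow is a box. Start with $P=\emptyset$. As long as some $\rho$ satisfies $\Pr[\mathit{sh}(W_\rho)\setminus P]\ge1/(64r^2)$, add $\mathit{sh}(W_\rho)$ to $P$. This stops after at most $64r^2$ steps.

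To bound $\Pr[P]$, partition $\Omega$ into cells $\Omega_\rho\subseteq W_\rho$ and discard the empty ones. Then $\psi_\Omega$ is the convex combination of the $\psi_{\Omega_\rho}$ with weights $\Pr[\Omega_\rho]/\Pr[\Omega]$. The cells of weight below $2^{-2q}$ have total weight at most $2^{-q}$. Every other cell has density at least $2^{-3q}$. For such a cell, (4) and the stopping condition give

$$\big(\mathbb E[\psi_{\Omega_\rho}1_{\overline P}]\big)^2\le64\cdot\frac1{64r^2}=\frac1{r^2}.$$

Hence $\mathbb E[\psi_\Omega1_P]\ge1-1/r-2^{-q}\ge1-2/r$. Applying (4) to $\Omega$ proves the claim:

$$\Pr[P]\ge(1-2/r)^2\cdot2^{-6b/q}=(1-2/r)^2\cdot2^{-6/r}\ge1-10/r .$$

*All blocks.* Let the small sketch $A$ accept at least half of $\Gamma^\ell$. Consider the words in which some block is accepted by a piece for that block of density below $2^{-3b}$. They have density at most $r4^b2^{-3b}<1/2$. So $A$ has a skeleton all of whose pieces have density at least $2^{-3b}$.

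The claim gives predicates $P_1,\dots,P_r$ for these pieces. By (1), $A$ realizes $P_1\times\dots\times P_r$. This predicate has density at least $(1-10/r)^r\ge2^{-16}$.

Let $\mathcal C$ consist of all products of $r$ unions of at most $64r^2$ boxes in $\Lambda^r$ that have density at least $2^{-16}$. A box is described by $2qr$ bits, and we may pad unions with empty boxes. So $\log|\mathcal C|\le128\,qr^4\le b^{17}$. ∎

**Proof of Lemma 3.** For $i=0,1,2$, put $\theta_i=2^{-(7-3i)b}$ and $\varepsilon_i=b^{4i-9}$. We construct families $\mathcal F_i$ of functions $\Lambda^{r^i}\to[0,b^6]$ that contain the zero function, satisfy $\log|\mathcal F_i|\le b^{5+34i}$, and have the following property.

> For every small $b$-ambiguous sketch $A$ of length $r^i$ with $\mu=\mathbb Eh_A\ge\theta_i$, some $F\in\mathcal F_i$ satisfies $\mu F\le h_A^\sharp$ and $\mathbb EF\ge1-\varepsilon_i$.

The lemma is the case $i=2$.

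*Base case.* Let $\mathcal F_0$ consist of the functions $\Lambda\to[0,2]$ whose values are multiples of $b^{-9}$. Then $\log|\mathcal F_0|=2q\log(2b^9+1)\le b^5$. A literal is satisfied by half of the columns, so $h_A^\sharp/\mu\le2$. Rounding this function down gives $F$.

*Induction step.* Let $M=b^{31}$. The family $\mathcal F_i$ consists of all functions

$$\max\Big(0,\ \frac1M\sum_{\nu=1}^M\min(G_\nu,b^6)-b^{-6}\Big),\tag{5}$$

where each $G_\nu$ is a $\otimes$-product of $r$ members of $\mathcal F_{i-1}$. It contains the zero function, and $\log|\mathcal F_i|\le Mr\log|\mathcal F_{i-1}|\le b^{5+34i}$.

Decompose $A$ as in (1). Write $\mu_{z,j}=\mathbb Eh_{A_{z,j}}$ and $\mu_z=\prod_j\mu_{z,j}$, so that $\sum_z\mu_z=\mu$. Every piece of a skeleton is $b$-ambiguous, because its input can be completed by words that the other pieces accept.

Call a piece *light* if the mean of its run count is below $\theta_{i-1}$. Call a skeleton *bad* if it has a light piece, and *good* otherwise. Run counts are integers, so the language of a light piece has density below $\theta_{i-1}$. The words with a run through a light piece thus have density at most $r4^b\theta_{i-1}$. Each has at most $b$ accepting runs. Therefore

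$$\sum_{z\text{ bad}}\mu_z\le br4^b\theta_{i-1}=b^42^{-b}\theta_i\le b^42^{-b}\mu .$$

For a bad skeleton, put $G_z=0$. For a good one, the induction hypothesis gives functions $F_{z,j}$ for its pieces, and we put $G_z=F_{z,1}\otimes\dots\otimes F_{z,r}$. Then

$$\mathbb EG_z\ge1-r\varepsilon_{i-1}=1-\varepsilon_i/b .$$

The pieces of a good skeleton satisfy $h_{A_{z,j}}\le b\le2^{8b}\mu_{z,j}$. Since $0\le\mu_{z,j}F_{z,j}\le h^\sharp_{A_{z,j}}$, Lemma 1 gives $\mathbb E[F_{z,j}^2]\le2^{16b/q}=2^{16/r}$. Hence $\mathbb E[G_z^2]\le2^{16}$.

Now define

$$G=\sum_z\frac{\mu_z}\mu\min(G_z,b^6).$$

By (1) and the properties of profiles, $\mu G\le h_A^\sharp$. Using $\min(G_z,b^6)\ge G_z-b^{-6}G_z^2$, we get

$$\mathbb EG\ge1-b^42^{-b}-\varepsilon_i/b-2^{16}b^{-6}.$$

It remains to prune. Sample $M$ skeletons independently, with probabilities $\mu_z/\mu$. At a fixed pattern, the sample average of $\min(G_z,b^6)$ differs from $G$ by more than $b^{-6}$ with probability at most $2\exp(-2b^7)$. There are at most $(2q)^{b^6}$ patterns, so some sample is within $b^{-6}$ of $G$ everywhere.

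The function $F$ that (5) assigns to this sample satisfies $G-2b^{-6}\le F\le G$. Thus $\mu F\le h_A^\sharp$ and

$$\mathbb EF\ge1-b^42^{-b}-\varepsilon_i/b-(2^{16}+2)b^{-6}\ge1-\varepsilon_i .$$

The last step uses that $\varepsilon_i\ge b^{-5}$ for $i\ge1$ and that $b$ is large. ∎

### A.2 Proofs for Section 6

**Proof of Lemma 7.** For $W\subseteq V$, let $\partial W$ be the set of edges with exactly one end in $W$.

We first note that $|W|=(|V|-1)/2$ implies $|\partial W|\ge\beta$. Both $W$ and its complement meet at least $\beta$ horizontal lines of the grid. If one of the two sets contains no full horizontal line, then every horizontal line it meets has an edge in $\partial W$. If both contain one, then every vertical line has an edge in $\partial W$.

For $S\subseteq E$, write $\chi_S=\prod_{e\in S}\xi_e$. Consider the polynomial

$$\Phi=\sum_{W\subseteq V,\ |W|<|V|/2}(-1)^{|W|}\chi_{E\setminus\partial W}.$$

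The grid is connected, so only $W=\emptyset$ contributes to the monomial $\chi_E$. Its coefficient is $1$.

On values in $\{-1,1\}$, we have $\chi_{E\setminus\partial W}=\chi_E\prod_{v\in W}\chi_{\partial\{v\}}$. If $v$ is violated, then $\chi_{\partial\{v\}}=1$. The terms for $W\not\ni v$ and $W\cup\{v\}$ then cancel whenever both occur. So on inputs that violate $v$, $\Phi$ agrees with the sum $\Phi_v$ of the terms with $v\notin W$ and $|W|=(|V|-1)/2$. The degree of $\Phi_v$ is at most $m-\beta$.

Substitute $\xi_e=\tau(e,\alpha_e)$, and view $\Phi$ and $\Phi_v$ as matrices. Each row is a multilinear polynomial in $\tau$. Row $\alpha$ of $\Phi$ contains the monomial $\prod_e\tau(e,\alpha_e)$, and no other row does. Hence $\Phi$ has rank $g^m$.

The rows of $\Phi_v$ are spanned by monomials that omit at least $\beta$ edges and use one of $g$ variables for each remaining edge. Hence

$$\operatorname{rank}\Phi_v\le\sum_{j\ge\beta}\binom mj g^{m-j}\le g^m\sum_{j\ge\beta}(m/g)^j\le2^{1-\beta}g^m .$$

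Now let $1=\sum_i\lambda_ih_i$, where $h_i$ vanishes unless $v_i$ is violated. Multiplying entrywise by $\Phi$ gives $\Phi=\sum_i\lambda_ih_i\cdot\Phi_{v_i}$. The rank of an entrywise product is at most the product of the ranks. So $g^m\le2^{1-\beta}g^m\sum_i\operatorname{rank}h_i$. ∎

**Proof of Lemma 8.** Choose all $v_{\pi,j}$ independently and uniformly. We say that $\pi$ *avoids* $(u_1,\dots,u_\kappa)\in V^\kappa$ if $v_{\pi,j}\ne u_j$ for all $j$. This has probability $(1-1/|V|)^\kappa\le T^{-2}$. A fixed tuple is thus avoided by $\kappa$ or more indices with probability at most $T^\kappa T^{-2\kappa}=T^{-\kappa}$.

Since $|V|<T$, there is an assignment under which every tuple is avoided by fewer than $\kappa$ indices. Given a sieve, pick a violated vertex in each gadget input. Every index that passes the sieve avoids this tuple. ∎

**Proof of Lemma 9.** The words of $L$ have length $b^{O(1)}$, so both automata can store the current position and recognize words of the wrong length. Given $\pi$ and the position, $O(\log b)$ bits suffice to decide deterministically whether $\pi$ passes the current segment. In a sieve, one stores at most four pointers, a sign, and a flag.

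The automaton for $L$ guesses $\pi$ and checks all segments. It is unambiguous by (CONFLICT).

For $\overline L$, identify $\{0,\dots,T-1\}$ with the field of $T$ elements. Order and differences of sieve numbers still refer to the integers. The automaton guesses an affine permutation $f$ of the field and a set $R$ of at most two indices. It performs two tasks in parallel.

- It checks that each index in $R$ fails some segment.
- It maintains a *watch list*. Index $\pi$ enters the list at the beginning of sieve $f(\pi)$, and leaves it at the end of the first segment it fails from then on.

The automaton blocks if the list would exceed three entries. It accepts if the checks for $R$ succeed and the final list is contained in $R$. It uses $O(\log b)$ bits of memory, so it has $b^{O(1)}$ states.

*Soundness.* Every index enters the list. In an accepting run, it either leaves the list or belongs to $R$. In both cases it fails a segment, so the word is in $\overline L$.

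*Completeness.* Fix a word of the right length in $\overline L$, and put $D=wT/\ell$. Call $\pi$ *lucky* if it passes sieve $f(\pi)$. A uniformly random affine permutation sends two given distinct indices to two given distinct sieves with probability $1/(T(T-1))$. By Lemma 8, the expected number of lucky pairs with $0<f(\pi')-f(\pi)<D$ is at most

$$\frac{TD\kappa^2}{T(T-1)}\le\frac{2\kappa^2w}{\ell}=O\big(b^{-2/3}\log^3b\big)<1 .$$

Choose $f$ without such a pair, and consider the list at the end of sieve $j$. All its members are lucky, so at most one has $f(\pi)>j-D$. A member with $f(\pi)\le j-D$ has passed all segments from sieve $j-D$ to sieve $j$. These include $w$ consecutive columns, so by (CONFLICT) there is at most one such member.

The list therefore has at most two entries at the end of each sieve, and at most three at any time. Take the final list as $R$. Since the word is not in $L$, each member of $R$ fails some segment, and the automaton accepts. ∎
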